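\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorema}{Theorem A}
\numberwithin{equation}{section}

\begin{document}

\title[The two-phase problem for H\"ormander operators]
{The two-phase problem for the harmonic measure of H\"ormander operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be the sub-Laplacian of a system of smooth H\"ormander vector fields
in $\R^N$, $N\geq3$, and let $\omega^+,\omega^-$ be the $L$-harmonic measures
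of two arbitrary disjoint bounded open sets. We prove that, wherever
$\omega^+$ and $\omega^-$ are mutually absolutely continuous, they are carried
by an intrinsically rectifiable set on which they are equivalent to the
Hausdorff measure of codimension one. This extends the solution of Bishop's
two-phase conjecture to all Carnot groups and, more generally, to
Carnot-Carath\'eodory spaces. We also prove that the converse statement, which
is true for the Laplacian, fails in the first Heisenberg group: the harmonic
measures of the two sides of an intrinsic $C^1$ surface may be mutually
singular.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the two-phase problem for the harmonic measure of
subelliptic operators. The problem asks what can be said about the common
boundary of two disjoint open sets at the places where their harmonic measures
have the same null sets. For the Laplacian in the plane the answer is due to
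Bishop, Carleson, Garnett, and Jones \cite{BCGJ} and to Bishop \cite{Bi1}, who
conjectured in \cite{Bi2} that a similar result holds in all dimensions.
Kenig, Preiss, and Toro \cite{KPT} found the dimension of the set of mutual
absolute continuity for two-sided NTA domains. Its rectifiability was proved in
\cite{AMT} under a capacity density condition, and then in \cite{AMTV} in the
following form.

\begin{theorema}[Azzam, Mourgoglou, Tolsa, Volberg]
Let $\Omega^+,\Omega^-\subset\R^N$, $N\geq3$, be disjoint domains whose
harmonic measures are mutually absolutely continuous on a Borel set $E$. Then
$E$ has an $(N-1)$-rectifiable subset of full harmonic measure on which both
harmonic measures are mutually absolutely continuous with the Hausdorff measure
$\HH^{N-1}$.
\end{theorema}

Puliatti \cite{Pu} treated uniformly elliptic operators with H\"older
coefficients, and Prats and Tolsa \cite{PT} characterized the Reifenberg flat
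domains for which $\log\frac{d\omega^-}{d\omega^+}$ has vanishing mean
oscillation. See \cite{To} for a recent survey.

Theorem A and these later results depend on the Alt-Caffarelli-Friedman
monotonicity formula, which bounds the density of harmonic measure from above.
They also depend on rectifiability criteria in terms of Riesz transforms, such
as that of Girela-Sarri\'on and Tolsa \cite{GT}, which bound it from below.
Both tools break down for sub-Laplacians. In the first Heisenberg group
$\mathbb H^1$ the natural monotonicity formula is false \cite{FF}, and the Riesz
transform is unbounded on some intrinsic Lipschitz graphs \cite{CLY}; see
\cite{HJ} for more on singular integrals in this setting. In Carnot groups of
step at least $3$ even the differentiation theorem for general Radon measures
fails \cite{LR}. As far as we know, the validity of Theorem A was open in every
non-commutative Carnot group, even for NTA domains. Here we establish it for all
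H\"ormander sums of squares.

Let $X=(X_1,\dots,X_m)$ be smooth real vector fields in $\R^N$, $N\geq3$, whose
iterated brackets span $\R^N$ at every point, and let
$$L=-\sum_{i=1}^mX_i^*X_i,\qquad X_i^*=-X_i-\operatorname{div}X_i.$$
Balls and Lipschitz constants refer to the Carnot-Carath\'eodory distance $d$,
and $V(x,r)=|B(x,r)|$ is the Lebesgue measure of $B(x,r)$. The Hausdorff
measure of codimension one is
$$\HH(A)=\lim_{\delta\to0}\,\inf\Big\{\sum_i\frac{|B_i|}{r(B_i)}:
A\subset\bigcup_iB_i,\ r(B_i)<\delta\Big\}.$$
In a Carnot group of homogeneous dimension $Q$ this is a multiple of the
spherical measure of dimension $Q-1$. An \emph{$X$-regular hypersurface} is a
set which is locally the zero set of a continuous function $G$ whose
distributional gradient $XG$ is continuous and does not vanish. A set is
\emph{$X$-rectifiable} if $\HH$-almost all of it is covered by countably many
such hypersurfaces. These are the notions of Franchi, Serapioni, and Serra
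Cassano \cite{FSS}. Finally, in a Carnot group we put
$$\beta(x,r)=\inf_\ell\frac{|B(x,r)\cap\{\ell>0\}\setminus\Omega^+|+
|B(x,r)\cap\{\ell<0\}\setminus\Omega^-|}{V(x,r)},$$
where $\ell$ ranges over the functions such that $X\ell$ is a non-zero
constant. The sets $\{\ell>0\}$ are the vertical half-spaces.

\begin{theorem}\label{teo1}
Let $\Omega^+,\Omega^-\subset\R^N$ be disjoint bounded open sets. Denote by
$\omega^\pm$ and $g^\pm$ their $L$-harmonic measures and Green functions
(extended by zero) with poles $p^\pm\in\Omega^\pm$. Suppose that $\omega^+$ and
$\omega^-$ are mutually absolutely continuous on a Borel set $E$, and let
$h=\frac{d\omega^-|_E}{d\omega^+|_E}$. Then there is a Borel set $E'\subset E$
with $\omega^\pm(E\setminus E')=0$ such that:
\begin{itemize}
\item[(a)] $E'$ is $X$-rectifiable.
\item[(b)] The measures $\omega^+$, $\omega^-$, $\HH$ are mutually absolutely
continuous on $E'$, and for all $x\in E'$,
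$$0<\liminf_{r\to0}\frac{r\,\omega^+(B(x,r))}{V(x,r)}\leq
\limsup_{r\to0}\frac{r\,\omega^+(B(x,r))}{V(x,r)}<\infty.$$
\item[(c)] For each $x\in E'$ there is $\xi_x\in\R^m\setminus\{0\}$ such that
$$\lim_{r\to0}\fint_{B(x,r)}|h(x)Xg^+-Xg^--\xi_x|=0.$$
\item[(d)] If $L$ is the sub-Laplacian of a Carnot group, then
$\int_0^1\beta(x,r)^2\,\frac{dr}r<\infty$ for all $x\in E'$.
\end{itemize}
\end{theorem}

Let us comment on the hypotheses. The open sets need not be connected or
regular for the Dirichlet problem, and their boundedness serves only to
guarantee that the Green functions exist. The vector fields need not be
linearly independent or equiregular, so Grushin type operators are included.
For $L=\Delta$ the argument proves Theorem A without monotonicity formulas or
singular integrals.

In Euclidean space there is a converse: two harmonic measures cannot be
mutually singular if the common boundary has a set of two-sided tangent points
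of positive surface measure. This follows from Dahlberg's theorem \cite{Da}.
Subelliptic versions of Dahlberg's theorem are known under an outer ball
condition \cite{CGN} and for the flag domains of $\mathbb H^1$ \cite{OV}.
However, (b) and (d) lead to the following.

\begin{theorem}\label{teo2}
In $\mathbb H^1$ there are disjoint bounded domains $\Omega^+,\Omega^-$ which
lie on the two sides of an $X$-regular hypersurface $\Sigma$, with
$0<\HH(\Sigma)<\infty$ and
$\partial\Omega^+\cap\partial\Omega^-=\overline\Sigma$, and whose harmonic
measures are mutually singular.
\end{theorem}

In particular, $\HH|_\Sigma$ is not absolutely continuous with respect to both
harmonic measures. So Dahlberg's theorem fails for intrinsic $C^1$ boundaries
in $\mathbb H^1$.

The proof of Theorem \ref{teo1} has three ingredients. The first one is the
idea behind the work of Prats and Tolsa \cite[Section 3]{PT}. They subtract
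from $\omega^+$ the multiple of $\omega^-$ given by a local mean of $h$. The
Riesz transform of this small measure controls the oscillation of the product
of the density of $\omega^+$ and the unit normal, and the normal is recovered
once the density is shown not to degenerate. That Riesz transform is, up to a
smooth term, the gradient of a combination of $g^+$ and $-g^-$, a function
which also appears in \cite{KT}, \cite{KPT}, and \cite{En}. We perform the same
subtraction at every scale. The oscillation of $h$, measured weakly as in
Wilson's intrinsic square function \cite{Wi}, is square summable over the
scales. A Campanato type iteration then propagates flatness from one ball to
all the smaller ones, with square summable errors.

The second ingredient is the existence of a first flat ball. This is a
quantitative form of the blowup argument in \cite{KPT}.

The third one replaces both the monotonicity formula and the criterion of
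\cite{GT}. In a flat ball, the distribution $X\chi_{\{g^+>0\}}$ is close to
$\omega^+$ times the normal \emph{divided} by the density. This vector
therefore behaves like a martingale with square summable relative increments,
and so it has a finite non-zero limit. In $\R^N$, the principle that square
summable flatness of a pointwise doubling measure implies rectifiability is due
to Azzam, Tolsa, and Toro \cite{ATT}, whose proof is different.

The surface in Theorem \ref{teo2} is a variant of the bumpy surfaces of Naor
and Young \cite{NY}. Chousionis, Li, and Young \cite{CLY} combined these with a
stopping time to obtain intrinsic Lipschitz graphs with large square functions.
The conclusion is reminiscent of the example of Kaufman and Wu \cite{KW} for
the heat equation.

The paper is organized as follows. Section \ref{sec2} gathers the background
material. In Section \ref{sec3} we find a set of positive measure which is flat
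at all small scales. Theorem \ref{teo1} is proved in Section \ref{sec4}, and
Theorem \ref{teo2} in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

The notation $a\lesssim b$ stands for $a\leq Cb$, and $a\approx b$ for
$a\lesssim b\lesssim a$. All our arguments are local. We work in a small
neighborhood of a point, with balls of small radius, and the constants may
depend on $X$ and on that neighborhood. The action of a measure or a
distribution $T$ on a function $\vphi$ is denoted by $T(\vphi)$. We set
$r_k=100^{-k}$.

\subsection{H\"ormander vector fields}

A function $H$ is called harmonic if $LH=0$. We will use the following standard
facts; see \cite{NSW}, \cite{SC}, \cite{CGL}, \cite{NS}, and the account in
\cite{CGN}.
\begin{itemize}
\item[(H1)] For some $Q$ and all $r\leq R$,
$(R/r)^N\lesssim V(x,R)/V(x,r)\lesssim(R/r)^Q$.
\item[(H2)] For each ball $B$ of radius $r$ there is
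$\vphi_B\in C_c^\infty(2B)$ such that $0\leq\vphi_B\leq1$, $\vphi_B=1$ on $B$,
and $r|X\vphi_B|+r^2|L\vphi_B|\lesssim1$.
\item[(H3)] If $H$ is harmonic in $2B$, then it is smooth and
$$\sup_B|X_{i_1}\cdots X_{i_j}H|\lesssim r^{-j}\fint_{2B}|H|,\qquad 0\leq j\leq3.$$
If moreover $H\geq0$, then $\sup_BH\lesssim\inf_BH$.
\item[(H4)] There is a local symmetric fundamental solution $\Gamma$, smooth
off the diagonal, with $L\Gamma(\cdot,y)=-\delta_y$ and
$\Gamma(x,y)\approx d(x,y)^2/V(x,d(x,y))$.
\end{itemize}
By (H3), each of the first two derivatives of $\Gamma$ along $X$, in either
variable, costs a factor $d(x,y)^{-1}$. We write
$\Gamma\tau=\int\Gamma(\cdot,z)\,d\tau(z)$. Since $N\geq3$, (H1) and Fubini's
theorem give, for $\mu\geq0$,
\begin{equation}\label{eqpot}
\Gamma(\mu|_{B(x,r)})(x)\approx\sum_{j\geq0}
\frac{(2^{-j}r)^2\,\mu(B(x,2^{-j}r))}{V(x,2^{-j}r)}.
\end{equation}

Lipschitz functions satisfy $|X\vphi|\leq\Lip\vphi$ a.e. The functions $w$ with
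$w,Xw\in L^1_{loc}$ form a lattice and obey the usual chain rule. In particular
$Xw=0$ a.e.\ on $\{w=0\}$. If in addition $Lw$ is a measure, then
$Lw(\vphi)=-\int Xw\cdot X\vphi$ for Lipschitz $\vphi$ with compact support.
See \cite{GN1} and \cite{GN2}.

We will also need an elementary remark. Suppose that $H$ is smooth and
$|XH-\xi|\leq|\xi|/4$ in $B(y,s)$, with $\xi\neq0$. Following the flow of
$\pm|\xi|^{-1}\sum_i\xi_iX_i$ from $y$ for time $s/2$, we find the centers of
two balls $B^\pm\subset B(y,s)$ of radius $s/10$ such that
\begin{equation}\label{eqsign}
\pm(H-H(y))\geq|\xi|s/4\quad\mbox{in $B^\pm$}.
\end{equation}
In particular, $\fint_{B(y,s)}|H|\gtrsim|\xi|s$.

\subsection{Potentials and subharmonic functions}

\begin{lemma}\label{lempot}
Let $\tau$ be a signed measure concentrated on a ball $B$ of radius $r$. Then
$$\int_B\Big(\frac{|\Gamma\tau|}r+|X\Gamma\tau|\Big)\lesssim
r\,\sup_\psi|\tau(\psi)|,$$
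where $\psi$ ranges over the functions on $B$ such that
\begin{equation}\label{eqhol}
|\psi|\leq1,\qquad|\psi(z)-\psi(z')|\leq(d(z,z')/r)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $k(y,z)$ be either $\Gamma(y,z)/r$ or a component of $X_y\Gamma(y,z)$. By
duality, it suffices to show that $\psi(z)=\frac cr\int_Bk(y,z)g(y)\,dy$
satisfies \eqref{eqhol} when $|g|\leq1$, for some small $c>0$. For $y,z\in B$
we have $|k(y,z)|\lesssim d(y,z)/V(z,d(y,z))$, and so $|\psi|\lesssim c$. Let
$s=d(z,z')$. The region $d(y,z)<4s$ contributes at most $Cs$ to
$\int_B|k(y,z)-k(y,z')|\,dy$. Elsewhere the integrand is at most
$Cs/V(z,d(y,z))$, which contributes $Cs\log(4r/s)\lesssim(rs)^{1/2}$.
\end{proof}

Suppose that $0\leq u\in L^1_{loc}$ and that $Lu=\mu$ is a non-negative
measure. In every ball $B$ the function $u+\Gamma(\mu|_B)$ agrees a.e.\ with a
harmonic function, and so $Xu\in L^1_{loc}$. We always take the representative
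of $u$ for which they agree everywhere. It is upper semicontinuous, and hence
non-negative at every point.

\begin{lemma}\label{lemsub}
For $u$ and $\mu$ as above and $B=B(x,r)$, we have:
\begin{itemize}
\item[(a)] $r^2\mu(B)\lesssim\int_{2B}u$ \ and \
$\sup_Bu+\Gamma(\mu|_B)(x)\lesssim\fint_{4B}u$.
\item[(b)] $\sup_Bu\lesssim u(x)+\Gamma(\mu|_{2B})(x)$.
\item[(c)] $|B\cap\{u=0\}|\,\fint_Bu\lesssim r^2\mu(2B)$.
\end{itemize}
\end{lemma}

\begin{proof}
First, $\mu(B)\leq\int u\,L\vphi_B$. Next, with $\vphi=\vphi_{2B}$ and
$y\in B$,
$$u(y)+\Gamma(\vphi\mu)(y)=\int u\,\big(2X\vphi\cdot X\Gamma(y,\cdot)+
\Gamma(y,\cdot)L\vphi\big)\lesssim\fint_{4B}u.$$
This proves (a). The function $H=u+\Gamma(\mu|_{2B})\geq u$ is harmonic in
$2B$, so that $\sup_Bu\lesssim\inf_BH$ by Harnack's inequality. This gives (b).
It also shows that $\Gamma(\mu|_{2B})\gtrsim\fint_Bu$ on $B\cap\{u=0\}$. As
$\int_B\Gamma(\mu|_{2B})\lesssim r^2\mu(2B)$, we get (c).
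\end{proof}

\subsection{Harmonic measure}

The harmonic measure $\omega$ of a bounded open set $\Omega$ with pole $p$ is
the exit distribution of the diffusion generated by $L$ and started at $p$. The
Green function $g\in L^1$ is the density of the expected occupation measure
before the exit time. It vanishes a.e.\ outside $\Omega$, and Dynkin's formula
says that $Lg=\omega-\delta_p$. Nothing else about harmonic measure will be
used.

\subsection{Differentiation and almost orthogonality}\label{secdif}

Let $\lambda$ and $\tau$ be finite Borel measures. By the $5r$-covering
theorem,
$$\lambda\Big(\Big\{x:\sup_r\frac{\tau(B(x,r))}{\lambda(B(x,5r))}>s\Big\}\Big)
\leq\frac{\|\tau\|}s.$$
Continuous functions are dense in $L^1(\lambda)$. So, given
$g\in L^1(\lambda)$, for $\lambda$-a.e.\ $x$ we have, as $r\to0$,
\begin{equation}\label{eqdif}
\tau(B(x,r))=O\big(\lambda(B(x,5r))\big),\qquad
\int_{B(x,r)}|g-g(x)|\,d\lambda=o\big(\lambda(B(x,5r))\big).
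\end{equation}
Taking as $\tau$ the Lebesgue measure, we obtain
\begin{equation}\label{eqlow}
\liminf_{r\to0}\frac{\lambda(B(x,r))}{V(x,r)}>0\quad\mbox{for $\lambda$-a.e.\ $x$}.
\end{equation}

For a ball $B$ of radius $r$, let $\cA_\lambda(B)$ be the set of functions
$\psi$ which satisfy \eqref{eqhol} everywhere, vanish outside $B$, and have
$\lambda(\psi)=0$.

\begin{lemma}\label{lemort}
For each $k$, let $\cB_k$ be a finite family of balls of radius $r_k/10$
(repetitions are allowed) whose triples have overlap bounded uniformly in $k$.
Let $a_B\in\cA_\lambda(B)$. Then, for all real $c_B$ and $g\in L^2(\lambda)$,
$$\Big\|\sum_Bc_Ba_B\Big\|_{L^2(\lambda)}^2\lesssim\sum_Bc_B^2\,\lambda(3B),
\qquad\sum_B\frac{|\lambda(ga_B)|^2}{\lambda(3B)}\lesssim\|g\|_{L^2(\lambda)}^2.$$
\end{lemma}

\begin{proof}
Let $B\in\cB_k$ and $B'\in\cB_{k'}$ intersect, with $k'\geq k$. Then
$B'\subset3B$ and $|\lambda(a_Ba_{B'})|\lesssim10^{k-k'}\lambda(B')$. For fixed
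$k,k'$, each $B'$ meets boundedly many balls $B$, while the balls $B'$ that
meet a given $B$ satisfy $\sum\lambda(B')\lesssim\lambda(3B)$. Together with
$2|c_Bc_{B'}|\leq c_B^2+c_{B'}^2$, this yields the first inequality. The second
one is its dual.
\end{proof}

\section{Flatness at all small scales}\label{sec3}

We are now under the assumptions of Theorem \ref{teo1}. We may suppose that
$E\subset\partial\Omega^+\cap\partial\Omega^-$. After splitting $E$ into
countably many parts, we may also suppose that it has small diameter and that
$1/2\leq c\,h\leq2$ on $E$ for some constant $c>0$. We write
$$u=g^+,\qquad v=c\,g^-,\qquad\mu=\omega^+,\qquad\nu=c\,\omega^-,\qquad
\lambda=\mu+\nu,\qquad f=\frac{d\mu}{d\lambda}.$$
Thus $uv=0$ a.e., $Lu=\mu$ and $Lv=\nu$ near $E$, and $0\leq f\leq1$. On $E$ we
can take $f=(1+ch)^{-1}\in[1/3,2/3]$. The basic objects are the functions
$$w_t=(1-t)u-tv,\qquad\mbox{which satisfy}\quad Lw_t=(f-t)\lambda.$$
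For $t\in[1/4,3/4]$ we have $w_t^+=(1-t)u$, $|w_t|\approx u+v$, and
$|Xw_t|\approx|Xu|+|Xv|$ a.e. We also set $A(x,r)=\fint_{B(x,r)}(u+v)$.

By exhaustion, it is enough to show that every compact set $E_0\subset E$ with
$\lambda(E_0)>0$ has a compact subset of positive measure satisfying (a)--(d).
In particular, we are free to shrink $E_0$.

\subsection{The balance between the two phases}

\begin{lemma}\label{lembal}
For $\lambda$-a.e.\ $x\in E$ there is $K<\infty$ such that
\begin{equation}\label{eqbal}
A(x,r_{k+1})\leq K\min\Big(\fint_{B(x,r_k)}u,\ \fint_{B(x,r_k)}v\Big)
\quad\mbox{for all $k\geq K$}.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry and (H1), it suffices to bound the mean of $u$ on $B(x,r_{k+1})$ by
that of $v$ on $B(x,r_k)$. By Section \ref{secdif}, we may assume that
$\mu(B(x,r))=O(\nu(B(x,5r)))$ and that \eqref{eqlow} holds for $\nu$ at $x$.

We claim that $u(x)=0$. By Lemma \ref{lemsub} (a) the series \eqref{eqpot}
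converges, and so $r^2\mu(B(x,r))/V(x,r)\to0$. If $u(x)>0$, then parts (a) and
(c) of that lemma show that $\{u=0\}$ has Lebesgue density zero at $x$. The
same is then true of $\{v>0\}$, and hence
$$\fint_{B(x,r)}v\leq o(1)\sup_{B(x,r)}v\leq o(1)\fint_{B(x,4r)}v.$$
So these means, and with them $\nu(B(x,r))$, decay faster than any power of
$r$. This contradicts \eqref{eqlow} and proves the claim.

Now Lemma \ref{lemsub} and \eqref{eqpot} give, with constants depending on $x$,
\[\sup_{B(x,r)}u\lesssim\Gamma(\mu|_{B(x,2r)})(x)\lesssim
\Gamma(\nu|_{B(x,10r)})(x)\lesssim\fint_{B(x,40r)}v.\qedhere\]
\end{proof}

We shrink $E_0$ so that \eqref{eqbal} holds on $E_0$ with a fixed $K$. From now
on the constants may depend on $K$, and in the next lemmas $r$ is one of the
radii $r_k$, $k\geq K$.

\begin{lemma}\label{lemmass}
If $x\in E_0$ and $A(x,r)\leq MA(x,10^{-4}r)$, then
$$\mu(B(x,r/50))\approx\lambda(B(x,r/2))\approx r^{-2}A(x,r)V(x,r),$$
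with constants depending on $M$.
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{lemsub} (a). Let $B'=B(x,r/100)$. By
\eqref{eqbal}, the means of $u$ and $v$ on $B'$ are $\gtrsim A(x,r)$. Since
$\sup_{B'}v\lesssim A(x,r)$, we get
$|B'\cap\{u=0\}|\geq|B'\cap\{v>0\}|\gtrsim|B'|$, unless $A(x,r)=0$. The lower
bound then follows from Lemma \ref{lemsub} (c).
\end{proof}

\subsection{Flat balls}

We say that $B=B(x,r)$ is \emph{$(\alpha,\kappa)$-flat}, with data $(t,H,\xi)$,
if $t\in[1/4,3/4]$, $H$ is harmonic in $B$, $\xi=XH(x)\neq0$, and
$$\fint_B\Big(\frac{|w_t-H|}r+|Xw_t-XH|\Big)\leq\alpha|\xi|,\qquad
r\sup_B|X^2H|\leq\kappa|\xi|.$$
Here $|X^2H|^2=\sum_{i,j}|X_iX_jH|^2$. Notice that then
$|XH-\xi|\leq\kappa|\xi|$ in $B$.

\begin{lemma}\label{lemflat}
Let $x\in E_0$ and let $B=B(x,r)$ be $(\alpha,\kappa)$-flat, with
$\alpha,\kappa$ small enough. Then $\sup_B|H|\lesssim|\xi|r$,
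\begin{equation}\label{eqsize}
\fint_{B'}(u+v)\approx|\xi|r\quad\mbox{for each ball $B'\subset B$ with
$10^{-5}r\leq r(B')\leq r$},
\end{equation}
and
\begin{equation}\label{eqmass}
\mu(B(x,r/50))\approx\lambda(B(x,r/2))\approx|\xi|\,|B|/r.
\end{equation}
\end{lemma}

\begin{proof}
The lower bound in \eqref{eqsize} follows from \eqref{eqsign}. Suppose that
$|H(x)|>2|\xi|r$. Then $H$ has constant sign in $B$, so that either $u$ or $v$
is bounded by $4|w_t-H|$ a.e.\ in $B$. By \eqref{eqbal},
$A(x,r/100)\lesssim\alpha|\xi|r$, which contradicts the lower bound just
proved. Thus $\sup_B|H|\lesssim|\xi|r$, and the upper bound in \eqref{eqsize}
follows. Lemma \ref{lemmass} then gives \eqref{eqmass}.
\end{proof}

\subsection{The oscillation of $f$ and the improvement of flatness}

For $x\in\supp\lambda$, define
$$\ve(x,r)=\sup_{a\in\cA_\lambda(B(x,r/20))}
\frac{|\lambda(fa)|}{\lambda(B(x,r/2))},\qquad
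\eta(x,r)=\frac{\int_{B(x,r/10)}|f-f(x)|\,d\lambda}{\lambda(B(x,r/2))}.$$

\begin{lemma}\label{lemsq}
There is a compact set $E_1\subset E_0$ with $\lambda(E_1)>0$ on which $f$ is
continuous and on which $\sum_{j\geq k}\ve(x,r_j)^2$ and $\eta(x,r_k)$ tend to
$0$ uniformly as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $\cB_k$ consist of the balls of radius $r_k/10$ centered in a maximal
$r_k/20$-separated subset of $E_0$, and put
$\gamma_B=\sup_{a\in\cA_\lambda(B)}|\lambda(fa)|$. Each $x\in E_0$ belongs to
$\frac12B$ for some $B\in\cB_k$. Then $B(x,r_k/20)\subset B$ and
$3B\subset B(x,r_k/2)$, so that $\ve(x,r_k)\lesssim\gamma_B/\lambda(3B)$. By
Lemma \ref{lemort},
$$\int\sum_B\frac{\gamma_B^2}{\lambda(3B)^2}\,\chi_B\,d\lambda\leq
\sum_B\frac{\gamma_B^2}{\lambda(3B)}\lesssim\|f\|^2_{L^2(\lambda)}<\infty.$$
Also, $\eta(x,r_k)\to0$ a.e.\ by \eqref{eqdif}. It remains to apply the
theorems of Egorov and Lusin.
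\end{proof}

\begin{lemma}\label{lemimp}
Let $x\in E_0$, and let $B=B(x,r)$ be $(\alpha,\kappa)$-flat with data
$(t,H,\xi)$. Suppose that $\alpha$, $\kappa$, $\ve=\ve(x,r)$, and
$\eta=\eta(x,r)$ are small enough. Then $B(x,r/100)$ is
$(\alpha',\kappa')$-flat with data $(t',H',\xi')$, where
$$\alpha'\lesssim\ve,\quad\ \kappa'\leq\frac\kappa{50}+C(\alpha+\ve),\quad\
|\xi'-\xi|\lesssim(\alpha+\ve)|\xi|,\quad\ |t'-f(x)|\lesssim\eta.$$
\end{lemma}

\begin{proof}
Let $\vphi=\vphi_{B(x,r/40)}$ and $t'=\lambda(\vphi f)/\lambda(\vphi)$. By
\eqref{eqmass},
$$\lambda(\vphi)\approx\lambda(B(x,r/2))\approx|\xi||B|/r.$$
Hence $|t'-f(x)|\lesssim\eta$, and so $t'\in[1/4,3/4]$. From the identity
$(t'-t)\lambda(\vphi)=\int(w_t-H)L\vphi$ we get $|t'-t|\lesssim\alpha$.

Consider the measure $\tau=\vphi\,(f-t')\lambda$, whose total mass is zero. Let
$\psi$ satisfy \eqref{eqhol} in $B(x,r/20)$ and put
$\bar\psi=\lambda(\vphi\psi)/\lambda(\vphi)$. Then $a=\vphi\,(\psi-\bar\psi)$
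is a bounded multiple of a function in $\cA_\lambda(B(x,r/20))$, and
$$|\tau(\psi)|=|\lambda(fa)|\lesssim\ve|\xi||B|/r.$$
By Lemma \ref{lempot},
\begin{equation}\label{eqtau}
\fint_{B(x,r/20)}\Big(\frac{|\Gamma\tau|}r+|X\Gamma\tau|\Big)\lesssim\ve|\xi|.
\end{equation}
The function $H'=w_{t'}+\Gamma\tau$ is harmonic in $B(x,r/40)$, and
$$H'-H=(w_t-H)+(t-t')(u+v)+\Gamma\tau.$$
So the mean of $|H'-H|$ on that ball is $\lesssim(\alpha+\ve)|\xi|r$. By (H3),
$$|X(H'-H)|+r|X^2(H'-H)|\lesssim(\alpha+\ve)|\xi|\quad\mbox{in $B(x,r/100)$}.$$
This gives the estimate for $\xi'=XH'(x)$, and in particular
$|\xi'|\geq|\xi|/2$. The bound for $\kappa'$ follows too, and the one for
$\alpha'$ follows from \eqref{eqtau}.
\end{proof}

\subsection{The first flat ball}

\begin{lemma}\label{lemfirst}
Given $\delta>0$, there are arbitrarily large $k_0$ for which some compact set
$F\subset E_1$ with $\lambda(F)>0$ has the following property: $B(x',r_{k_0})$
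is $(\delta,\delta)$-flat for every $x'\in F$.
\end{lemma}

\begin{proof}
Choose $x\in E_1$ satisfying \eqref{eqlow} and the second statement in
\eqref{eqdif} for $g=f$ and $g=\chi_{E_1}$. By Lemma \ref{lemsub} (a),
$\liminf_{r\to0}r^{-2}A(x,r)>0$. Hence there are arbitrarily small $r=r_k$ such
that $A(x,r)\leq10^9A(x,10^{-4}r)$. The notation $o(\cdot)$ below refers to
these radii. Write $\Theta=A(x,r)/r$, $V=V(x,r)$, and $t=f(x)$. By Lemma
\ref{lemmass},
$$\mu(B(x,r/50))\approx\lambda(B(x,r/2))\approx\Theta V/r.$$
The function $H=w_t+\Gamma\big((f-t)\lambda|_{B(x,r/10)}\big)$ is harmonic in
$B(x,r/10)$. By Lemma \ref{lempot},
\begin{equation}\label{eqclose}
\fint_{B(x,r/10)}\Big(\frac{|w_t-H|}r+|Xw_t-XH|\Big)=o(\Theta).
\end{equation}
By (H3), the derivatives of $H$ of order $j\leq3$ along $X$ are
$O(\Theta r^{1-j})$ in $B(x,r/20)$. Further, for $\vphi=\vphi_{B(x,r/50)}$,
\begin{equation}\label{eqHplus}
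\int H^+L\vphi=(1-t)\mu(\vphi)+o(\Theta V/r)\gtrsim\Theta V/r.
\end{equation}

We claim that there is $y\in B(x,r/25)$ with $H(y)=0$ and
$|XH(y)|\gtrsim\Theta$. Let $s\in(0,1)$ be such that $|XH|<s\Theta$ on
$\{H=0\}\cap B(x,r/25)$. We have to show that $s\gtrsim1$. Put $H_i=X_iH$, and
let $b_i$ be the truncation of $H_i$ at the levels $\pm s\Theta$. In
$B(x,r/25)$, the function $H_i-b_i$ vanishes near $\{H=0\}$, and
$\sum_iX_i^*H_i=0$. Integrating by parts,
$$\int H^+L\vphi=-\sum_i\int_{\{H>0\}}H_iX_i\vphi=
\sum_i\int_{\{H>0\}}\big(\vphi\,X_i^*b_i-b_iX_i\vphi\big).$$
On the other hand,
$$\int\vphi\,|X_ib_i|^2=\int\vphi\,X_ib_i\,X_iH_i=
\int b_i\,X_i^*(\vphi X_iH_i)\lesssim s\,\Theta^2V/r^2.$$
By the Cauchy-Schwarz inequality, $\int H^+L\vphi\lesssim s^{1/2}\Theta V/r$.
In view of \eqref{eqHplus}, the claim follows.

Let $\theta$ be a power of $1/100$, small depending on $\delta$, and put
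$r_{k_0}=\theta r$. In $B(y,3\theta r)$ we have $|XH|\approx\Theta$ and
$\theta r|X^2H|\lesssim\theta\,\Theta$. By \eqref{eqclose}, if $r$ is small
enough, then $B(x',\theta r)$ is $(\delta,\delta)$-flat whenever
$d(x',y)\leq\theta r$.

Finally, let $B'=B(y,\theta r/2)$. From \eqref{eqsign} and \eqref{eqclose} we
get $\fint_{B'}u\gtrsim\theta\,\Theta r$ and $|B'\cap\{u=0\}|\gtrsim|B'|$ for
small $r$. So $\lambda(2B')\geq c(\theta)\Theta V/r$, by Lemma \ref{lemsub}
(c). Since $\lambda(B(x,r/10)\setminus E_1)=o(\Theta V/r)$, the set
$F=E_1\cap\overline{2B'}$ has positive measure when $r$ is small.
\end{proof}

\subsection{The good set $F$}

Fix a small $\delta>0$. Take $F$ and $k_0$ as in Lemma \ref{lemfirst}, with
$k_0$ so large that $\sum_{j\geq k_0}\ve(x,r_j)^2\leq\delta^2$ and
$\eta(x,r_k)\leq\delta$ for all $x\in F$ and $k\geq k_0$. Define
$$e_k(x)=2^{k_0-k}\delta+\sum_{j=k_0}^k2^{j-k}\,\ve(x,r_j),\qquad
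x\in F,\ k\geq k_0.$$
By Young's inequality and Lemma \ref{lemsq},
\begin{equation}\label{eqek}
\sup_{x\in F}\sum_{k\geq k_0}e_k(x)^2\lesssim\delta^2,\qquad
\lim_{k\to\infty}\sup_{x\in F}e_k(x)=0.
\end{equation}

\begin{lemma}\label{lemF}
If $\delta$ is small enough, the following holds for $x\in F$ and $k\geq k_0$.
\begin{itemize}
\item[(a)] $B(x,r_k)$ is $(Ce_k(x),Ce_k(x))$-flat, with data
$(t_k(x),H_{x,k},\xi_k(x))$ such that $|\xi_{k+1}(x)|\approx|\xi_k(x)|$ and
$t_k\to f$ uniformly on $F$.
\item[(b)] $\mu(B(x,s))\approx\lambda(B(x,s))\approx|\xi_k(x)|V(x,r_k)/r_k$ \
for $r_{k+2}\leq s\leq r_k/2$.
\item[(c)] $e_k(x')\lesssim e_k(x)$ if $x'\in F$ and $d(x,x')\leq r_k$.
\end{itemize}
The constants do not depend on $\delta$.
\end{lemma}

\begin{proof}
We iterate Lemma \ref{lemimp}, starting from
$\alpha_{k_0}=\kappa_{k_0}=\delta$. The parameters satisfy
$\alpha_{k+1}\lesssim\ve(x,r_k)$ and
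$\kappa_{k+1}\leq\kappa_k/50+C(\alpha_k+\ve(x,r_k))$. Since $e_k\leq2e_{k+1}$,
we get $\alpha_k+\kappa_k\lesssim e_k(x)\lesssim\delta$ by induction, and the
iteration never stops. This proves (a). Part (b) follows from \eqref{eqmass} at
the scales $r_k$ and $r_{k+2}$.

To prove (c), let $k_0<j\leq k$. If $a\in\cA_\lambda(B(x',r_j/20))$, then
$a/10\in\cA_\lambda(B(x,r_{j-1}/20))$. By (b),
$$\lambda(B(x',r_j/2))\approx\lambda(B(x',r_{j-1}/2))\geq
\lambda(B(x,r_{j-1}/4))\approx\lambda(B(x,r_{j-1}/2)).$$
Thus $\ve(x',r_j)\lesssim\ve(x,r_{j-1})$. As $\ve(x',r_{k_0})\leq\delta$, we
obtain (c).
\end{proof}

\section{Proof of Theorem \ref{teo1}}\label{sec4}

By Lemma \ref{lemF} (b), $|\xi_k(x)|$ is comparable to the density of $\mu$ at
the scale $r_k$. Its relative increments are only square summable, so it might
still tend to $0$ or to $\infty$. We exclude this at almost every point by
exhibiting some cancellation.

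\subsection{The distribution $D$}

Let $D=X\chi_{\{u>0\}}$. That is, $D(\vphi)=\int_{\{u>0\}}X^*\vphi\in\R^m$ for
Lipschitz $\vphi$ with compact support. For $x\in F$ and $k\geq k_0$, set
$$Y_k(x)=(1-t_k(x))\,\frac{\xi_k(x)}{|\xi_k(x)|^2}.$$

\begin{lemma}\label{lemsignset}
If $B$ is $(\alpha,\kappa)$-flat with data $(t,H,\xi)$ and $\kappa\leq1/2$, then
$$\big|\tfrac12B\cap\{|H|\leq|w_t-H|\}\big|\lesssim\alpha|B|.$$
\end{lemma}

\begin{proof}
Put $g=|w_t-H|$, $T=\max(-g,\min(H,g))$, $Z=|\xi|^{-1}\sum_i\xi_iX_i$, and
$\vphi=\vphi_{\frac12B}$. Almost everywhere on $\{|H|\leq g\}$ we have
$ZT=ZH\geq|\xi|/2$, and elsewhere $|ZT|\leq|Xg|$. Since $|T|\leq g$,
\[\frac{|\xi|}2\int_{\{|H|\leq g\}}\vphi\leq\int T\,Z^*\vphi+\int\vphi\,|Xg|
\lesssim\alpha|\xi||B|.\qedhere\]
\end{proof}

\begin{lemma}\label{lemD}
Let $x\in F$, $k\geq k_0$, and $B=B(x,r_k)$. Let $\vphi$ be Lipschitz.
\begin{itemize}
\item[(a)] If $\supp\vphi\subset\frac12B$, then
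$$|D(\vphi)-Y_k(x)\mu(\vphi)|\lesssim e_k(x)\,|Y_k(x)|\,\mu(\tfrac12B)\,
r_k\Lip\vphi.$$
\item[(b)] If $\supp\vphi\subset B'$, where $B'\subset B$ has radius
$10^{-5}r_k$, then
$$|D(\vphi)|\lesssim|Y_k(x)|\,\lambda(2B')\,r_k\Lip\vphi.$$
\end{itemize}
\end{lemma}

\begin{proof}
We omit $x$ and $k$ from the notation and assume that $\Lip\vphi=1$. Then
$|\vphi|\lesssim r$ and $|X^*\vphi|\lesssim1$.

(a) By Lemma \ref{lemF} (b), the right hand side is comparable to $e|B|$. By
Lemma \ref{lemsignset}, the sets $\{u>0\}=\{w_t>0\}$ and $\{H>0\}$ differ in
$\frac12B$ by a set of measure $\lesssim e|B|$. Therefore
$$|D(\vphi)-X\chi_{\{H>0\}}(\vphi)|\lesssim e|B|$$
and
$$|(1-t)\mu(\vphi)-LH^+(\vphi)|=\Big|\int\big(\chi_{\{w_t>0\}}Xw_t-
\chi_{\{H>0\}}XH\big)\cdot X\vphi\Big|\lesssim e|\xi||B|.$$
Since $H$ is smooth and has no critical points in $B$, there is a positive
measure $\delta_0(H)$ on $\{H=0\}$ such that
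$$X\chi_{\{H>0\}}=XH\,\delta_0(H),\qquad LH^+=|XH|^2\,\delta_0(H).$$
Moreover, $LH^+(\frac12B)\leq\int H^+L\vphi_{\frac12B}\lesssim|\xi||B|/r$ by
Lemma \ref{lemflat}, and $XH/|XH|^2=\xi/|\xi|^2+O(e/|\xi|)$. Hence
$$\Big|X\chi_{\{H>0\}}(\vphi)-\frac\xi{|\xi|^2}\,LH^+(\vphi)\Big|\lesssim e|B|.$$
These three estimates give (a).

(b) By \eqref{eqsize}, one of $u,v$ has mean $\gtrsim|\xi|r$ on $B'$. We apply
Lemma \ref{lemsub} (c) to that function. As $\{u>0\}\subset\{v=0\}$ a.e., we
find that one of the sets $B'\cap\{u=0\}$, $B'\cap\{u>0\}$ has measure
$\lesssim r\lambda(2B')/|\xi|$. This suffices, because $\int X^*\vphi=0$.
\end{proof}

Applying (a) at two points with the same function
$\vphi=\vphi_{B(x,r_k/10)}$, we get
\begin{equation}\label{eqYY}
|Y_k(x')-Y_k(x)|\lesssim e_k(x)|Y_k(x)|\quad\mbox{for $x,x'\in F$ with
$d(x,x')\leq r_k/4$}.
\end{equation}

\subsection{Non-degeneracy of the density}

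\begin{lemma}\label{lemconv}
Let $\cB_k$, $k\geq k_0$, be as in Lemma \ref{lemort}, with centers in $F$. For
$B\in\cB_k$ with center $x_B$, let $a_B$ be a function vanishing outside $B$
such that
$$\|a_B\|_\infty+r_k\Lip a_B\lesssim e_k(x_B).$$
If $\sum_B|\mu(a_B)|<\infty$, then the series
$\sum_k\big(\sum_{B\in\cB_k}a_B\big)$ converges $\mu$-a.e.\ in $F$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemF} (b), $\mu(\frac12B)\approx\mu(3B)$. So the functions
$\mu(a_B)\,\vphi_{\frac12B}/\mu(\vphi_{\frac12B})$ satisfy the same bounds as
$a_B$, and their sum converges absolutely in $L^1(\mu)$. Subtracting them, we
may assume that $\mu(a_B)=0$.

Given a point $y$, let $\pi(y)$ be a nearest point in $F$. If $y\in B\in\cB_k$,
then $e_k(x_B)\lesssim e_k(\pi(y))$ by Lemma \ref{lemF} (c). By \eqref{eqek},
the function $\sum_k\sum_{B\in\cB_k}e_k(x_B)^2\chi_B$ is bounded. Hence, by
Lemma \ref{lemort}, the series of the functions $S_k=\sum_{B\in\cB_k}a_B$
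converges in $L^2(\mu)$ to some function $S$.

Let $x\in F$, $n>k_0$, $\vphi=\vphi_{B(x,r_n)}$, and $\bar e_k=\sup_Fe_k$. For
$k\leq n$, the oscillation of $S_k$ on $\supp\vphi$ is
$\lesssim\bar e_kr_n/r_k$. For $k>n$, the vanishing means give
$$|\mu(\vphi S_k)|\lesssim\bar e_k\frac{r_k}{r_n}\,\mu(B(x,3r_n))\lesssim
\bar e_k\frac{r_k}{r_n}\,\mu(\vphi).$$
Consequently,
$$\Big|\frac{\mu(\vphi S)}{\mu(\vphi)}-\sum_{k\leq n}S_k(x)\Big|\lesssim
\sum_k100^{-|k-n|}\,\bar e_k\to0\quad\mbox{as $n\to\infty$}.$$
Finally, $\mu(\vphi S)/\mu(\vphi)\to S(x)$ for $\mu$-a.e.\ $x\in F$, by
\eqref{eqdif} and Lemma \ref{lemF} (b).
\end{proof}

\begin{lemma}\label{lemmain}
There is a compact set $F'\subset F$ with $\mu(F')>0$ on which $\xi_k$
converges uniformly to a continuous function $\xi$ without zeros.
\end{lemma}

\begin{proof}
\emph{Step 1: averaging operators.}
Let $s_k=r_k/100$ and let $\cN_k$ be a maximal $s_k$-separated subset of $F$.
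For $z\in\cN_k$, take a $1/s_k$-Lipschitz function $\psi_z$ with
$\chi_{B(z,2s_k)}\leq\psi_z\leq\chi_{B(z,3s_k)}$, and put
$$\zeta^k_z=\frac{\psi_z}{\max\big(1,\sum_{z'\in\cN_k}\psi_{z'}\big)},\qquad
Z_k=\sum_{z\in\cN_k}\zeta^k_z.$$
Then $\Lip\zeta_z^k\lesssim1/r_k$, $\mu(\zeta^k_z)\approx\mu(B(z,r_k/2))$, and
$Z_k=1$ where $\dist(\cdot,F)\leq s_k$. For a distribution $T$ acting on
Lipschitz functions, define
$$P_kT=\sum_{z\in\cN_k}\frac{T(\zeta^k_z)}{\mu(\zeta^k_z)}\,\zeta^k_z,\qquad
\mbox{so that}\quad\mu(P_kT)=T(Z_k).$$
By Lemma \ref{lemD} (a) and Lemma \ref{lemF} (b),
\begin{equation}\label{eqPD}
|P_jD(x)-Y_k(x)|\lesssim e_k(x)|Y_k(x)|\quad\mbox{for $x\in F$ and $j=k,k+1$}.
\end{equation}

\emph{Step 2: decomposition of $P_{k+1}D-P_kD$.}
Fix $k$ and let $\sigma=10^{-5}r_k=s_{k+1}/10$. Take a Lipschitz partition of
unity $\{\vartheta_i\}$ on the set $\{\dist(\cdot,F)\leq3s_k\}$, with
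$\Lip\vartheta_i\lesssim1/\sigma$ and $\supp\vartheta_i\subset B(y_i,\sigma)$,
where the points $y_i$ belong to that set and are $\sigma/4$-separated. Let
$x_i\in F$ be nearest to $y_i$, and put
$$T_i=\vartheta_i\,\big(D-Y_k(x_i)\mu\big),\qquad
W=\sum_i\vartheta_i\,Y_k(x_i).$$
For $j=k,k+1$ we have $P_jD=\sum_iP_jT_i+P_j(W\mu)$. Since $Z_j=1$ on $F$, it
follows that, on $F$,
\begin{equation}\label{eqdec}
P_{k+1}D-P_kD=\sum_i(P_{k+1}-P_k)T_i+\sum_{z\in\cN_{k+1}}b^{k+1}_z-
\sum_{z\in\cN_k}b^k_z,
\end{equation}
where
$$b^j_z=\zeta^j_z\,\Big(\frac{\mu(\zeta^j_zW)}{\mu(\zeta^j_z)}-W\Big).$$

To each summand on the right hand side of \eqref{eqdec} we assign the ball $B$
of radius $r_k/10$ whose center $x_B$ is the corresponding point $x_i$ or $z$.
We call this summand, with its sign, $g_B$. The resulting family $\cB_k$ is as
in Lemma \ref{lemconv}. Each $g_B$ vanishes outside $B$, and
\begin{equation}\label{eqgB}
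\|g_B\|_\infty+r_k\Lip g_B\lesssim e_k(x_B)\,|Y_k(x_B)|.
\end{equation}
For the first sum this follows from Lemma \ref{lemD} (a), applied to the
functions $\vartheta_i\zeta_z^j$. For the other two it follows from
\eqref{eqYY}, because $W-Y_k(z)=\sum_i\vartheta_i\,(Y_k(x_i)-Y_k(z))$ on
$\supp\zeta_z^j$.

\emph{Step 3: the means.}
Clearly $\mu(b_z^j)=0$. For $g_B=(P_{k+1}-P_k)T_i$ we have
$\mu(g_B)=T_i(Z_{k+1}-Z_k)$. This vanishes if $\dist(y_i,F)\leq9\sigma$, since
then $Z_k=Z_{k+1}=1$ on $B(y_i,\sigma)$. Otherwise,
$$B(y_i,2\sigma)\subset R_k:=\{s_{k+1}/2\leq\dist(\cdot,F)\leq4s_k\},$$
and $|\mu(g_B)|\lesssim|Y_k(x_i)|\,\lambda(B(y_i,2\sigma))$ by Lemma \ref{lemD}
(b). The sets $R_k$ have bounded overlap. Therefore
\begin{equation}\label{eqmeans}
\sum_k\sum_{B\in\cB_k}\frac{|\mu(g_B)|}{|Y_k(x_B)|}\lesssim
\sum_k\lambda(R_k)<\infty.
\end{equation}

\emph{Step 4: conclusion.}
Let $\Phi(Y)=(\log|Y|,\,Y/|Y|)$ for $Y\in\R^m\setminus\{0\}$. Then
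$|\Phi'(Y)|\lesssim|Y|^{-1}$ and $|\Phi''(Y)|\lesssim|Y|^{-2}$. Recall that
$e_k\lesssim\delta$ is small. By Taylor's formula and
\eqref{eqYY}--\eqref{eqgB}, for $x\in F$,
$$\Phi(P_{k+1}D(x))-\Phi(P_kD(x))=\sum_{B\in\cB_k}a_B(x)+O(e_k(x)^2),\qquad
a_B:=\Phi'(Y_k(x_B))\,g_B.$$
By \eqref{eqgB} and \eqref{eqmeans}, Lemma \ref{lemconv} applies to the
components of the functions $a_B$. The error terms are summable by
\eqref{eqek}. So the continuous functions $\Phi(P_kD)$ have a finite limit
$\mu$-a.e.\ in $F$. By Egorov's theorem they converge uniformly on a compact
set $F'\subset F$ with $\mu(F')>0$. Thus $P_kD$ converges uniformly on $F'$ to
a continuous function without zeros, and by \eqref{eqPD} and \eqref{eqek} so
does $Y_k$. The lemma follows, since $\xi_k=(1-t_k)Y_k/|Y_k|^2$ and $t_k$
converges uniformly to the continuous function $f$.
\end{proof}

\subsection{End of the proof of Theorem \ref{teo1}}

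We check that $F'$ satisfies (a)--(d).

\smallskip
\emph{Proof of (b).}
By Lemmas \ref{lemF} (b) and \ref{lemmain}, $\mu(B(x,r))\approx V(x,r)/r$ for
all $x\in F'$ and all small $r$, with constants depending on $F'$. Let
$S\subset F'$ be a Borel set. Each small ball $B$ meeting $S$ has
$\mu(B)\lesssim|B|/r(B)$, and so $\mu(S)\lesssim\HH(S)$. The $5r$-covering
theorem gives $\HH(S)\lesssim\mu(U)$ for every open set $U\supset S$. Hence
$\mu(S)\approx\HH(S)$. In particular $\HH(F')<\infty$, and thus $|F'|=0$.

\smallskip
\emph{Proof of (c).}
For $x\in F'$ and $t=f(x)$, Lemma \ref{lemF} (a) gives
$$\fint_{B(x,r_k)}|Xw_t-\xi(x)|\lesssim\big(|t-t_k(x)|+e_k(x)\big)|\xi_k(x)|+
|\xi_k(x)-\xi(x)|\to0.$$
By (H1) the same holds for all radii. It remains to notice that $w_t$ is a
positive multiple of $h(x)g^+-g^-$.

\smallskip
\emph{Proof of (a).}
We use a Whitney extension. Write $\rho=\dist(\cdot,F')$ and let $U$ be a small
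neighborhood of $F'$. By (H1) and (H2), there is a smooth partition of unity
$\{\vartheta_i\}$ on $U\setminus F'$, with bounded overlap, such that
$\supp\vartheta_i\subset B(y_i,\rho(y_i)/10)$ and
$|X\vartheta_i|\lesssim1/\rho(y_i)$. Let $x_i\in F'$ be nearest to $y_i$, let
$k_i$ be the largest $k$ with $r_k\geq10\rho(y_i)$, and write
$H_i=H_{x_i,k_i}$ and $t_i=t_{k_i}(x_i)$. Define
$$G=\sum_i\vartheta_iH_i\ \mbox{ in $U\setminus F'$},\qquad G=0\ \mbox{ in $F'$}.$$
By Lemma \ref{lemflat}, $|G|\lesssim\rho$.

Suppose that $y\in\supp\vartheta_i\cap\supp\vartheta_j$. Then $H_i$ and $H_j$
are harmonic in $B(y,\rho(y))$. We compare them with $w_{t_i}$ and $w_{t_j}$,
and use (H3) and \eqref{eqsize}, to get
$$|H_i(y)-H_j(y)|\lesssim\big(e_{k_i}(x_i)+e_{k_j}(x_j)+|t_i-t_j|\big)\rho(y)
=o(\rho(y)),$$
uniformly as $\rho(y)\to0$. Hence, for $y\in\supp\vartheta_j$,
$$XG(y)=\sum_i\vartheta_i(y)XH_i(y)+\sum_i(H_i(y)-H_j(y))X\vartheta_i(y)
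=\xi(x_j)+o(1).$$
So $XG$, defined in $U\setminus F'$, extends continuously to $U$ with the
values $\xi$ on $F'$. Since $d$ is a length metric and $|G|\lesssim\rho$, the
function $G$ is locally Lipschitz in $U$. Its distributional gradient is
therefore a locally bounded function. As $|F'|=0$, this gradient coincides with
the continuous extension above. Thus $F'$ lies in the $X$-regular hypersurface
$\{G=0,\ XG\neq0\}$.

\smallskip
\emph{Proof of (d).}
In a Carnot group there is a function $\ell$ with $X\ell\equiv\xi_k(x)$ and
$\ell(x)=H_{x,k}(x)$, and it is harmonic. The ball $B(x,r_k)$ is
$(Ce_k(x),0)$-flat with data $(t_k(x),\ell,\xi_k(x))$. Where
$|\ell|>|w_{t_k(x)}-\ell|$, the functions $\ell$ and $w_{t_k(x)}$ have the same
sign. So almost every such point lies in $\Omega^+$ if $\ell>0$, and in
$\Omega^-$ if $\ell<0$. By Lemma \ref{lemsignset}, $\beta(x,r)\lesssim e_k(x)$
for $r_{k+1}/2\leq r\leq r_k/2$, and (d) follows from \eqref{eqek}.
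\hfill$\square$

\section{Proof of Theorem \ref{teo2}}\label{sec5}

We realize $\mathbb H^1$ as $\R^3$, with coordinates $(x,y,t)$ and
$X_1=\partial_x$, $X_2=\partial_y+x\,\partial_t$. The ball with center
$(x_0,y_0,t_0)$ and radius $r$ is comparable to the box
$$|x-x_0|<r,\qquad|y-y_0|<r,\qquad|t-t_0-x_0(y-y_0)|<r^2.$$
If $X\ell$ is constant, then $\partial_t\ell=[X_1,X_2]\ell=0$.

For a smooth function $\phi(y,t)$, write
$\nabla^\phi\phi=\partial_y\phi+\phi\,\partial_t\phi$. We will use the
following result of Ambrosio, Serra Cassano, and Vittone \cite{ASV}. Suppose
that smooth functions $\phi_n$ on $\R^2$ converge uniformly to $\phi$, and that
$\nabla^{\phi_n}\phi_n$ also converges uniformly. Then the graph
$\{x=\phi(y,t)\}$ is an $X$-regular hypersurface, on which $\HH$ is locally
comparable to $dy\,dt$.

\subsection{Construction of the surface}

Let $S=(0,1)^2$. Fix a smooth function $\gamma:\R^2\to[0,1]$ with
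$\{\gamma>0\}=S$, and a smooth function $\psi$ with
$\chi_{[-1,1]}\leq\psi\leq\chi_{[-2,2]}$. We define smooth functions $\phi_n$,
vanishing outside $S$, starting from $\phi_1=0$.

Suppose that $\phi_1,\dots,\phi_n$ are given, and let $j=j(n)$ satisfy
$2^j\leq n<2^{j+1}$. Put
$$G_n=\nabla^{\phi_n}\phi_n,\qquad M_n=G_n-G_{2^j},\qquad
a_n=2^{-j/2}\,\gamma\;\psi(2^{j/4}M_n).$$
Let $T_n$ solve $\partial_yT_n+\phi_n\partial_tT_n=0$ with $T_n(0,t)=t$. By the
method of characteristics, $T_n$ is smooth in $\R^2$ and $\partial_tT_n>0$. For
a small number $\rho_n>0$, set
$$\phi_{n+1}=\phi_n+\rho_n\,a_n\,(\partial_tT_n)^{-1/2}\,\sin(T_n/\rho_n^2).$$
Below, the constants in $O_n(\cdot)$ depend on $\phi_1,\dots,\phi_n$, but not
on $\rho_n$ or on the point. The equation for $T_n$ gives
\begin{equation}\label{eqG}
G_{n+1}=G_n+\tfrac12a_n^2\sin(2T_n/\rho_n^2)+O_n(\rho_n).
\end{equation}
We choose $\rho_n<\rho_{n-1}$, with $\rho_0=1$,  so small that the error in
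\eqref{eqG} is at most $4^{-j}$,
$$\|\phi_{n+1}-\phi_n\|_\infty\leq2^{-n-1}\rho_{n-1}^2,\quad\mbox{and}\quad
\Big|\int M_na_n^2\sin(2T_n/\rho_n^2)\,dy\,dt\Big|\leq4^{-j}.$$
The last condition can be met by the Riemann-Lebesgue lemma. Finitely many
other smallness conditions on $\rho_n$ appear in the proof of Lemma
\ref{lembeta}. The sequence $\phi_n$ converges uniformly to a function $\phi$
with $|\phi|\leq1/2$ and $\|\phi-\phi_{n+1}\|_\infty\leq\rho_n^2$.

\begin{lemma}\label{lemG}
The sequence $G_n$ converges uniformly, and $\sum_na_n^2=\infty$ a.e.\ in $S$.
\end{lemma}

\begin{proof}
We have $a_n^2\leq2^{-j}$, and $a_n=0$ where $|M_n|\geq2\cdot2^{-j/4}$. For a
fixed $j$, the errors in \eqref{eqG} add up to at most $2^{-j}$. Thus
$|G_n-G_{2^j}|\lesssim2^{-j/4}$ for $2^j\leq n\leq2^{j+1}$, which proves the
first statement.

By \eqref{eqG} and the choice of $\rho_n$,
$\int M_{n+1}^2\leq\int M_n^2+C4^{-j}$ whenever $j(n+1)=j(n)$. Since
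$M_{2^j}=0$, we get $\int M_n^2\lesssim2^{-j}$. So the set
$S_n=\{|M_n|>2^{-j/4}\}$ has area $\lesssim2^{-j/2}$, and
$\sum_n2^{-j(n)}\chi_{S_n}$ is finite a.e. On the other hand,
$\sum_n2^{-j(n)}=\infty$, and $a_n^2=2^{-j(n)}\gamma^2$ outside $S_n$.
\end{proof}

By \cite{ASV}, the graph $\Sigma$ of $\phi$ over $S$ is an $X$-regular
hypersurface with $0<\HH(\Sigma)<\infty$ and
$\HH(\overline\Sigma\setminus\Sigma)=0$. We define
$$\Omega^\pm=\{(x,y,t):\ (y,t)\in S,\ |x|<1,\ \pm(x-\phi(y,t))>0\}.$$
These are disjoint domains with
$\partial\Omega^+\cap\partial\Omega^-=\overline\Sigma$.

\subsection{End of the proof of Theorem \ref{teo2}}

\begin{lemma}\label{lembeta}
If the numbers $\rho_n$ decrease fast enough, then
$\int_0^1\beta(P,r)^2\,\frac{dr}r=\infty$ for $\HH$-a.e.\ $P\in\Sigma$.
\end{lemma}

\begin{proof}
Let $P=(x_0,y_0,t_0)\in\Sigma$. Given $n$, write $a=a_n(y_0,t_0)$,
$r=\rho_n\,(\partial_tT_n(y_0,t_0))^{-1/2}$, and $\theta=T_n/\rho_n^2$.
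Consider the parallelogram
$$\Pi=\{(y,t):\ |y-y_0|<r,\ |t-t_0-x_0(y-y_0)|<\pi r^2\}$$
and its translate $\Pi'=\Pi+(0,\pi r^2)$. Both lie in $S$ when $n$ is large.
Since $x_0=\phi_n(y_0,t_0)+O_n(\rho_n)$, Taylor's formula gives, on
$\Pi\cup\Pi'$,
$$\phi(y,t)=\phi_n(y_0,t_0)+G_n(y_0,t_0)(y-y_0)+a\,r\sin\theta(y,t)+O_n(r^2)$$
and $\partial_t\theta=r^{-2}(1+O_n(r))$. The functions $G_n$ are uniformly
bounded. So, if $\rho_n$ is small enough, then $|\phi-x_0|\lesssim r$ on
$\Pi\cup\Pi'$ and
$$I:=\int_\Pi|\phi(y,t+\pi r^2)-\phi(y,t)|\,dy\,dt=
2ar\int_\Pi|\sin\theta|\,dy\,dt+O_n(r^5)\geq(ca-2^{-n})\,r^4,$$
for some absolute constant $c>0$.

The number $I$ is the volume of the set of points $Z$ lying over $\Pi$ such
that one of $Z$ and $Z'=Z+(0,0,\pi r^2)$ is in $\Omega^+$ and the other is in
$\Omega^-$. Both points belong to $B(P,Cr)$. Every function $\ell$ in the
definition of $\beta$ has $\ell(Z)=\ell(Z')$. So, unless $\ell(Z)=0$, one of
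the two points lies in
$(\{\ell>0\}\setminus\Omega^+)\cup(\{\ell<0\}\setminus\Omega^-)$. Hence
$$\beta(P,s)\gtrsim c\,a_n(y_0,t_0)-2^{-n}\quad\mbox{for $Cr\leq s\leq2Cr$}.$$
If the $\rho_n$ decrease fast enough, these intervals are pairwise disjoint and
tend to $0$. The lemma now follows from Lemma \ref{lemG}.
\end{proof}

Suppose that $\omega^+$ and $\omega^-$ are not mutually singular. Then they are
mutually absolutely continuous on some Borel set $E\subset\overline\Sigma$ with
$\omega^+(E)>0$. Let $E'$ be given by Theorem \ref{teo1}. By part (d) and Lemma
\ref{lembeta}, $\HH(E')=0$. By part (b), $\omega^+(E)=\omega^+(E')=0$, which is
a contradiction.
\hfill$\square$

\end{document}
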